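\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

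\begin{document}
\title[Unimodal maps with non-integer exponents]{Typical dynamics and the phase-parameter relation for unimodal maps with non-integer exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large real $\ell$, almost every unimodal map $|x|^\ell+c$ has a physical measure whose basin has full Lebesgue measure. More precisely, almost every such map is regular, or stochastic, or has bounded geometry. Results of this kind were known for even integers $\ell$. Although $|x|^\ell$ has no holomorphic extension, we construct a norm in which Thurston's pullback does not expand. It yields a univalent phase-parameter map, with bounds independent of the combinatorics.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The main conjectures of one-dimensional dynamics are expected to hold for a critical point of any real order $\ell>1$. Their proofs, however, usually pass through holomorphic dynamics, and so require $\ell$ to be an integer of the appropriate parity. The model example is the family
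\[
f_a(x)=a(|x|^\ell-1),\qquad 0<a\le 2^{1/\ell}.
\]
The map $f_a$ is linearly conjugate to $|x|^\ell+c$ with $c=-a^{\ell/(\ell-1)}$. It preserves the interval $[-p_a,p_a]$, where $p_a$ is its positive fixed point.

An invariant probability measure is \emph{physical} if its basin, the set of points whose Birkhoff averages converge to it, has positive Lebesgue measure. Hofbauer and Keller \cite{HK} showed that a unimodal map may have no physical measure. Palis \cite{P} conjectured that such behavior is exceptional. For our family, his conjecture predicts that almost every $f_a$ has a physical measure with a basin of full measure. The two basic cases are those of a \emph{regular} map, which has a periodic attractor, and of a \emph{stochastic} map, which has an absolutely continuous invariant probability measure.

Let us recall what is known. Jakobson's theorem \cite{J}, in the strong form due to Gao and Shen \cite{GS}, applies to all real exponents, but it only concerns perturbations of maps which already have some expansion. Statements about \emph{almost every} parameter have relied on complex methods. For $\ell=2$, Lyubich \cite{L1,L2}, using a criterion of Martens and Nowicki \cite{MN}, proved that almost every map is regular or stochastic. Avila and Moreira \cite{AM} strengthened ``stochastic'' to ``Collet--Eckmann''. For even integers $\ell$, Bruin, Shen and van Strien \cite{BSS2} proved that almost every map has a physical measure. Avila, Lyubich and Shen \cite{ALS} then showed that almost every map is regular, Collet--Eckmann or infinitely renormalizable; see also \cite{AL}. All these works use holomorphic motions to transfer information from the phase space to the parameter space.

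Gorbovickis and Yampolsky brought non-integer exponents within the reach of the analytic theory. They proved hyperbolicity of renormalization for critical circle maps with exponents close to odd integers \cite{GY1}, and for unimodal maps with exponents close to even integers \cite{GY2}. Their method is perturbative, and the admissible range of exponents depends on a bound for the combinatorics. A measure-theoretic description of the parameter space requires estimates which hold for all combinatorics at once. On the topological side, Levin, Shen and van Strien \cite{LSS} obtained transversality for large real $\ell$ under a combinatorial restriction, and monotonicity of entropy is the subject of the recent preprint \cite{BR}. We use neither result.

In this paper we work with an arbitrary sufficiently large real exponent, which need not be close to an integer. We
\begin{enumerate}
\item construct a norm on quadratic differentials which is not increased by the push-forward under $|x|^\ell$;
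\item use it to build a holomorphic, univalent phase-parameter map with uniform bounds;
\item deduce that almost every $f_a$ has a physical measure.
\end{enumerate}

\begin{theorem}[{\bf Physical measures}]\label{main1}
There exists $\ell_0$ such that for every real $\ell\ge\ell_0$ and Lebesgue almost every $a\in(0,2^{1/\ell}]$, the map $f_a$ has a physical measure whose basin has full measure in $[-p_a,p_a]$.
\end{theorem}

To give a more precise statement, for $r>0$ we set
\[
\beta_a(r)=r^{-\ell}\sup|U|.
\]
The supremum is taken over all $n\ge0$ and all components $U$ of $f_a^{-n}(-r,r)$ which contain the critical value, and $\sup\emptyset=0$. A non-regular map $f_a$ has \emph{bounded geometry} if $\liminf_{r\to0}\beta_a(r)>0$. This is a strong form of recurrence, of which the Feigenbaum map is an example.

\begin{theorem}[{\bf Typical dynamics}]\label{main2}
Let $\ell\ge\ell_0$ be real. For Lebesgue almost every $a\in(0,2^{1/\ell}]$ one of the following holds:
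\begin{enumerate}[(i)]
\item $f_a$ is regular;
\item $|Df_a^n(f_a(0))|\to\infty$, and $f_a$ is stochastic;
\item $f_a$ has bounded geometry.
\end{enumerate}
\end{theorem}

The theorem covers infinitely renormalizable parameters as well as finitely renormalizable ones. It is derived from a phase-parameter relation, which we now formulate. Let $f=f_{a_0}$ with $1<a_0\le2^{1/\ell}$. For $0<r\le1$ put
\[
S_r=\{x:\ f^n(x)=0\text{ for some }n\ge1,\text{ and }|f^j(x)|\ge r\text{ for }0\le j<n\}.
\]
A \emph{net of depth $m$} is a finite set $P$ such that
\begin{itemize}
\item $0\in P\subset S_{2^{-m}}\cup\{0\}$ and $f(P\setminus\{0\})\subset P$;
\item for $0\le j\le m$ the set $P$ contains a point $x_j\in S_{2^{-j}}\cap[2^{-j},2^{1-j})$, where $x_0=1$.
\end{itemize}

\begin{theorem}[{\bf Phase-parameter relation}]\label{main3}
For every real $\ell\ge\ell_0$ and every $\eps>0$ there exists $\delta>0$ with the following property. Let $P$ be a net for $f=f_{a_0}$, let $\xi_1=\min f(P\setminus\{0\})$, and let $\xi_0\in P$, $\xi_0<\xi_1$, be such that
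\[
\tau_0=\frac{f(0)-\xi_0}{\xi_1-\xi_0}
\]
satisfies $|\tau_0|<\delta$. Then there are holomorphic functions $a(\tau)$ and $H_\tau(x)$, $x\in P$, on the disk $|\tau|<\delta$, real for real $\tau$, such that $a(\tau_0)=a_0$, $H_{\tau_0}=\mathrm{id}$, and
\begin{enumerate}[(i)]
\item $H_\tau$ is injective, fixes $0$ and $1$, and $f_{a(\tau)}\circ H_\tau=H_\tau\circ f$ on $P\setminus\{0\}$, the powers being defined by continuation in $\tau$;
\item $f_{a(\tau)}(0)=H_\tau(\xi_0)+\tau\,(H_\tau(\xi_1)-H_\tau(\xi_0))$;
\item for distinct $x,y,z\in P$,
\[
\left|\log\left(\frac{H_\tau(x)-H_\tau(y)}{H_\tau(x)-H_\tau(z)}\cdot\frac{x-z}{x-y}\right)\right|\le\eps\left(1+\left|\log\frac{|x-y|}{|x-z|}\right|\right);
\]
\item the function $a(\tau)$ is univalent.
\end{enumerate}
\end{theorem}

Note that $\delta$ does not depend on $a_0$, on the depth of the net, or on the lengths of its orbits.

Our results fall short of the full conjecture in two respects. The constant $\ell_0$ is large, and we have not tried to estimate it. Also, we expect that the parameters with bounded geometry form a set of measure zero, but we do not prove this.

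Let us describe the main difficulty. The usual proof that Thurston's pullback does not expand \cite{DH,T} rests on the fact that the push-forward of a quadratic differential does not increase its $L^1$-norm. In logarithmic coordinates, the map $|x|^\ell$ replaces a strip of height $\ell$ by a cylinder of circumference $2$. If $\ell$ is even, the strip is cut into $\ell/2$ layers, which are added up. Otherwise a fraction of a layer is left over. We place it in the middle of the strip, and show that its cost is paid by cancellation between the other layers. For this we need a Harnack inequality, and so we replace the $L^1$-norm by the least mass of a slowly varying majorant.

Several tools are borrowed. The idea of iterating lifts of holomorphic motions comes from \cite{LSS}. Asymptotically holomorphic extensions were used for unimodal maps in \cite{GSS}. The quantity $\beta_a$ is a variant of the backward contraction of Rivera-Letelier \cite{RL}. The separate treatment of maps with bounded geometry follows \cite{BSS2}.

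The paper is organized as follows. In \S\ref{sec:prelim} we collect facts from real dynamics and conformal geometry. In \S\ref{sec:spaces} we introduce the functional spaces. The push-forward estimate is proved in \S\ref{sec:push}. In \S\ref{sec:pull} we construct the pullback operator and prove Theorem~\ref{main3}. Theorems \ref{main1} and \ref{main2} are proved in \S\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\ell\ge10$. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when also $Y\lesssim X$. The dependence of $C$ on parameters is specified as we go. Integrals over planar sets are taken with respect to area.

\subsection{Real dynamics}\label{sec:real}
The map $f=f_a$ has negative Schwarzian derivative. We use the following standard facts; see \cite{MS}.

Diffeomorphic branches of iterates of $f$ expand cross-ratios, and satisfy the Minimum Principle and the Koebe Principle. In particular, for such a branch $g$,
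\begin{equation}\label{eq:cr}
|g'(x)g'(y)|\le\left(\frac{g(x)-g(y)}{x-y}\right)^2.
\end{equation}
The map $f$ has at most one non-repelling cycle. If there is one, then it attracts almost every point, and $f$ is regular. This is the case for $a\le1$. If $f$ is not regular, then:
\begin{itemize}
\item there is no interval on which all iterates are monotone;
\item orbits which avoid a given neighborhood of $0$ are uniformly expanding;
\item $f$ is ergodic with respect to Lebesgue measure \cite{BL}.
\end{itemize}
By ergodicity, a physical measure has a basin of full measure. If $f$ is infinitely renormalizable, then the unique invariant measure on $\omega(0)$ is physical.

A symmetric interval $I$ is \emph{nice} if the orbit of $\partial I$ does not enter $I$. The component $I'\ni0$ of the domain of the first return map to $I$ is then nice too. The \emph{principal nest} $I^{n+1}=(I^n)'$ starts with the symmetric interval bounded by the orientation reversing fixed point. We need two theorems of Bruin, Shen and van Strien, both proved by real methods.

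\begin{theorem}\label{thm:bss}
Let $g$ be a $C^3$ unimodal map with negative Schwarzian derivative, a non-flat critical point $0$, and no periodic attractor.
\begin{enumerate}[(a)]
\item \cite{BSS1} If $|Dg^n(g(0))|\to\infty$, then $g$ is stochastic.
\item \cite{BSS2} If $g$ is non-renormalizable, $0$ is recurrent, and the principal nest satisfies $\liminf|I^{n+1}|/|I^n|>0$, then $g$ has a physical measure.
\end{enumerate}
\end{theorem}

The next lemma goes back to Guckenheimer \cite{G}.

\begin{lemma}\label{lem:guck}
Let $f$ be non-regular, $x\ne0$ and $n\ge1$. If $|f^j(x)|\ge|x|$ for $0<j<n$ and $|f^n(x)|\le|x|$, then $|Df^n(x)|>1$.
\end{lemma}
\begin{proof}
We use induction on $n$. If $|f^j(x)|=|x|$ for some $0<j\le n$, then $x$ or $-x$ is periodic. Hence $|Df^j(x)|>1$, and the induction hypothesis applies to the rest of the orbit.

Otherwise all the inequalities are strict on a maximal open interval around $x$. Its endpoints are nonzero, since $0$ is not periodic, and they fall under the first case. The Minimum Principle completes the proof.
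\end{proof}

\begin{lemma}\label{lem:net}
If $f$ is non-regular, then $S_r\cap[r,2r)\neq\emptyset$ for all $0<r\le1$.
\end{lemma}
\beg{proof}
Let $K$ be the closure of $S_r\cup\{0\}$. This set is symmetric and contains $1$. For $|x|>r$ we have $x\in K$ if and only if $f(x)\in K$. It follows that the extreme points of $K$ are $\pm p_a$.

Let $x$ be the least positive point of $K$, and suppose that $x\ge2r$. Every gap of $K$ other than $\pm(0,x)$ is mapped diffeomorphically onto a gap. So the gap $(X,f(x))$ containing $f((r,x))$ is mapped onto $\pm(0,x)$ by an iterate $f^{n-1}$. We take $n$ minimal and put $g=f^n$.

If $X\le f(0)$, then $|g|$ maps $[0,x]$ monotonically into itself, and $f$ is regular. Hence $X=f(y)$ with $0<y\le r$. By \eqref{eq:cr} applied to $f^{n-1}$,
\[
|g'(x)g'(y)|\le\frac{\ell^2(xy)^{\ell-1}x^2}{(x^\ell-y^\ell)^2}\le\frac{\ell^2\,2^{1-\ell}}{(1-2^{-\ell})^2}<1.
\]
On the other hand, the intermediate iterates of $x$ and $y$ have modulus at least $x$. If $g(y)=0$, then $|g(x)|=x$, and both factors on the left exceed $1$ by Lemma~\ref{lem:guck}. If $g(x)=0$, then the left side equals $|Dg^2(y)|$, which exceeds $1$ by the same lemma. This is a contradiction.
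\end{proof}

\subsection{The hyperbolic metric}
Let $\rho$ be the density of the hyperbolic metric of curvature $-1$ on a simply connected domain $\Omega$. By the theorems of Koebe and Bieberbach,
\begin{equation}\label{eq:koebe}
\tfrac12\le\rho\cdot\dist(\cdot,\partial\Omega)\le2,\qquad|\nabla\log\rho|\le2\rho.
\end{equation}
Suppose $\Omega_1\subsetneq\Omega_2$ are simply connected, and put $\varphi=\rho_2/\rho_1<1$. A univalent map $a_1z+a_2z^2+\dots$ of $\DD$ into itself satisfies Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$. In invariant form it reads
\begin{equation}\label{eq:pick}
|\nabla\log\varphi|\le2(1-\varphi)\rho_1.
\end{equation}
In particular, $|\nabla\log(1-\varphi)|\le2\rho_1$.

\subsection{Straight embeddings}
For an embedding $h\colon\RR\to\CC$, let $\Delta(x,y)$ be a continuous symmetric branch of $\log\frac{h(x)-h(y)}{x-y}$. We say that $h$ is \emph{$\eps$-straight} if
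\[
|\Delta(x,y)-\Delta(x,z)|\le\eps\left(1+\left|\log\frac{|x-y|}{|x-z|}\right|\right)\qquad\text{for }y,z\ne x.
\]
It is \emph{normalized} if $h(0)=0$ and $h(1)=1$. In this case we choose $\Delta(0,1)=0$, and set $\log h(x)=\log x+\Delta(0,x)$ for $x>0$.

We always assume that $\eps\le1/10$. Then $h$ is quasisymmetric and $\Gamma=h(\RR)$ is a quasiline, with absolute constants.

Let $h$ be normalized, with $\eps$ small. We denote by $\rho$ the hyperbolic density of the two components of $\CC\setminus\Gamma$. We let $d(w)$ be the hyperbolic distance from $w$ to whichever of the points $\pm i$ lies in the same component. The Riemann map of a quasidisk and its inverse are H\"older, so for $|w|\le4$ we have
\begin{equation}\label{eq:holder}
e^{-Cd(w)}\lesssim\dist(w,\Gamma)\lesssim e^{-d(w)/C},
\end{equation}
with absolute constants.

\section{The functional spaces}\label{sec:spaces}

\subsection{Weights and quadratic differentials}
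\begin{definition}
A \emph{weight} on a simply connected domain is a positive, integrable, locally Lipschitz function $W$ such that
\[
|\nabla\log(W/\rho^2)|\le30\rho.
\]
If $\Gamma$ is a Jordan curve through $\infty$, a \emph{weight for $\Gamma$} is a function which is a weight on each component of $\CC\setminus\Gamma$.
\end{definition}

We transform weights as area densities, so the definition is conformally invariant. Weights form a convex cone. By \eqref{eq:koebe} they satisfy the Harnack inequality $|\nabla\log W|\le34\rho$. By \eqref{eq:pick}, the restriction of a weight from $\Omega_2$ to $\Omega_1$ is a weight with some room to spare:
\begin{equation}\label{eq:restrict}
|\nabla\log(W/\rho_1^2)|\le\bigl(30-26(1-\varphi)\bigr)\rho_1.
\end{equation}

Let $\cQ(\Gamma)$ be the space of rational quadratic differentials $Q(w)\,dw^2$ such that $Q=O(w^{-3})$ at $\infty$ and all poles of $Q$ are simple and lie on $\Gamma$. A \emph{vector field} is an arbitrary function $v\colon\Gamma\to\CC$. We put
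\begin{gather*}
\langle Q,v\rangle=\sum_{w\in\Gamma}v(w)\Res_wQ,\\
\|Q\|=\inf\Bigl\{\int W:\ W\text{ is a weight for }\Gamma,\ W\ge|Q|\Bigr\},\qquad
N(v)=\sup_{Q\ne0}\frac{|\langle Q,v\rangle|}{\|Q\|}.
\end{gather*}
Vector fields modulo affine ones are exactly the linear functionals on $\cQ(\Gamma)$.

For distinct $X,Y,Z\in\Gamma$, consider $Q=(Y-Z)/((w-X)(w-Y)(w-Z))$. By \eqref{eq:koebe}, the function $|Q|$ is itself a weight. Such differentials span $\cQ(\Gamma)$, so $\|\cdot\|$ is a norm. Estimating $\int|Q|$, we get
\begin{equation}\label{eq:three}
\left|\frac{v(X)-v(Y)}{X-Y}-\frac{v(X)-v(Z)}{X-Z}\right|\lesssim N(v)\left(1+\left|\log\frac{|X-Y|}{|X-Z|}\right|\right).
\end{equation}

\subsection{Flat functions}\label{sec:flat}
Let $\Gamma=h(\RR)$, where $h$ is normalized and $\eps$-straight with $\eps$ small. By \eqref{eq:holder} and the Harnack inequality, there is an absolute constant $k_0$ such that every weight satisfies
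\begin{equation}\label{eq:growth}
W(w)\lesssim\bigl(W(i)+W(-i)\bigr)\dist(w,\Gamma)^{-k_0},\qquad|w|\le4.
\end{equation}
We fix a large absolute integer $k>k_0+2$.

A function $F\in C^k(\CC)$ is \emph{flat} if it is supported in $|w|\le3$, and $\db F$ vanishes on $\Gamma$ together with its derivatives of order less than $k$. For flat $F$, the Cauchy--Pompeiu formula gives
\begin{equation}\label{eq:pompeiu}
\langle Q,F\rangle=-\frac1\pi\int Q\,\db F.
\end{equation}
If $|Q|\le W$, then by \eqref{eq:growth} the integrand is $O\bigl((W(i)+W(-i))\|F\|_{C^k}\bigr)$.

We need one specific flat function. Fix a real polynomial $\phi$ with $\phi(0)=1$ and $\phi(1)=0$, whose derivatives of orders $1,\dots,k+2$ vanish at $0$ and $1$. Define $\chi_h$ on $\Gamma$ by
\begin{equation}\label{eq:chi}
\chi_h(h(x))=\begin{cases}1,&|x|\le1/4,\\[2pt]
\phi\left(\dfrac{h(x)-h(\pm1/4)}{h(\pm1/2)-h(\pm1/4)}\right),&1/4\le\pm x\le1/2,\\[8pt]
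0,&|x|\ge1/2.\end{cases}
\end{equation}
On each of the five arcs, $\chi_h$ is a polynomial in $w$. Since $\Gamma$ has bounded turning, the jets of these polynomials, together with the zero jet on $|w|\ge2$, form a Whitney field. By Whitney's theorem, $\chi_h$ extends to a flat function supported in $|w|\le2$, whose $C^k$-norm is bounded by an absolute constant $C_0$.

By a \emph{cutoff} we mean any flat function $\chi$ with $\chi(0)=1$ and $\|\chi\|_{C^k}\le2C_0$.

\section{Push-forward by a non-integer power}\label{sec:push}

Let $h$ and $\Gamma$ be as in \S\ref{sec:flat}. For small $\eps$ the set
\[
\Gamma^*=\{0\}\cup\{\pm h(x)^{1/\ell}:\ x>0\}
\]
is a Jordan curve through $\infty$; this will be clear from \S\ref{sec:layers}. A vector field $v$ on $\Gamma$ with $v(0)=0$ lifts to $\Gamma^*$:
\[
v^*(0)=0,\qquad v^*(z)=\frac{z\,v(w)}{\ell w}\quad\text{for }z=\pm w^{1/\ell}.
\]
For $Q\in\cQ(\Gamma^*)$ we define $Q_*\in\cQ(\Gamma)$ by $\langle Q_*,v\rangle=\langle Q,v^*\rangle$.

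We will see that $\|Q_*\|\le\|Q\|$. We also need a definite loss of norm at the unit scale. There is none when $Q$ looks like $dz^2/z^2$, and so we add a correction of rank one. It involves the differential
\[
Q_0(w)=\frac{p-1}{w(w-p)(w-1)},\qquad p=h(1/4).
\]
Note that $\langle Q_0,v\rangle=v(p)/p$ whenever $v(0)=v(1)=0$.

\begin{proposition}\label{prop:push}
There exists $\ell_0$ such that for every $\ell\ge\ell_0$ there are positive constants $\eta,\theta,\eps_0,C$ with the following property. Let $h$ be normalized and $\eps_0$-straight, and let $\chi$ be a cutoff. Let $Q\in\cQ(\Gamma^*)$, and let $W\ge|Q|$ be a weight for $\Gamma^*$. Put
\[
Q^\flat=Q_*-\eta\langle Q_*,w\chi\rangle Q_0.
\]
Then there exist a number $\omega_0>0$ and a weight $W'$ for $\Gamma$ such that
\begin{enumerate}[(i)]
\item $|Q^\flat|\le W'$ and $\int W'\le\int W-\theta\omega_0$;
\item $W'(\pm i)\le C\omega_0$ and $|\nabla\log(W'/\rho^2)|\le(30-\theta e^{-2d})\rho$;
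\item $|\langle Q_*,F\rangle|\le C\omega_0\|F\|_{C^k}$ for every flat $F$;
\item $|Q(z)|\le C\omega_0$ for $|z-i|\le1/2$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. In \S\ref{sec:layers} and \S\ref{sec:cost} all implicit constants are absolute, $\ell$ is large and $\eps$ is small.

\subsection{Decomposition into layers}\label{sec:layers}
We put $w=e^{\pi\zeta}$ and $z=e^{\pi\zeta/\ell}$, with $\zeta=t+is$, and we express all differentials and weights in the coordinate $\zeta$.

Let $\gamma$ be the curve $\pi^{-1}\log h((0,\infty))$. Let $\gamma'$ be the lift of $h((-\infty,0))$ which lies between $\gamma$ and $\gamma+2i$. By straightness, there is a smooth function $\sigma$ with $\sigma(0)=0$ and $|\sigma'|\lesssim\eps$ such that the \emph{height}
\[
y=s-\sigma(t)
\]
is $O(\eps)$ on $\gamma$ and $1+O(\eps)$ on $\gamma'$.

Let $\Pi$ be the region between $\gamma$ and $\gamma+2i$, and let $\Sigma$ be the region between $\gamma$ and $\gamma+i\ell$. Then $\Pi\setminus\gamma'$ represents $\CC\setminus\Gamma$, while $\Sigma$ and $\Sigma+i\ell$ represent the components of $\CC\setminus\Gamma^*$. Put
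\[
q(\zeta)=Q(\zeta)+Q(\zeta+i\ell),\qquad V(\zeta)=W(\zeta)+W(\zeta+i\ell).
\]
The function $q$ has period $i\ell$. The function $V\ge|q|$ is a weight on $\Sigma$, and $\int_\Sigma V=\int W$.

Let $\omega(t)$ be the value of $V$ at the point of height $\ell/2$ over $t$, and set $\omega_0=\omega(0)$. By the Harnack and Cauchy inequalities, for $\ell/10\le y\le9\ell/10$ we have
\begin{equation}\label{eq:slow}
V\asymp\omega(t),\qquad|\nabla V|+|q'|+|\omega'|\lesssim\omega(t)/\ell.
\end{equation}

The fields $v$ and $v^*$ have the same expression in the coordinate $\zeta$. Hence $Q_*$ is the $2i$-periodic meromorphic function which has the same principal parts on $\gamma$ as $q$, has no poles in $\Pi$, and tends to $0$ as $t\to\pm\infty$.

To write it down, we invert the operator $\cS F(\zeta)=\int_0^2F(\zeta+is)\,ds$. Let
\[
\cK F(\zeta)=-\frac\pi8\int_{C_\zeta}\frac{F(u)\,du}{\sinh^2(\pi(u-\zeta)/2)},
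\]
where $C_\zeta$ is the curve of constant height through $\zeta-i$, oriented to the right. The kernel is $O(e^{-\pi|\Re(u-\zeta)|})$. We claim that
\begin{equation}\label{eq:invert}
\cK\cS F=F
\end{equation}
for holomorphic $F$ of slow growth. Indeed, if $E'=F$, then $\cS F(u)=-i(E(u+2i)-E(u))$. The kernel is $2i$-periodic, so \eqref{eq:invert} follows by taking the residue at $u=\zeta$ in the region between $C_\zeta$ and $C_\zeta+2i$.

The same computation on a finite part of this region gives a truncated version. If $F$ is only known to be holomorphic and $O(1)$ over an interval containing $\Re\zeta\pm T$, where $T\ge1$, then \eqref{eq:invert} holds with the integral taken over this interval, up to an error $O(e^{-T})$.

The operator $\cK$ commutes with translations. So in the middle part of $\Sigma$ the function $G=\cK q$ satisfies
\begin{equation}\label{eq:G}
\cS G=q,\qquad G=q/2+O(\omega/\ell),\qquad|G'|\lesssim\omega/\ell.
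\end{equation}

Let $n=\lfloor\ell/4\rfloor-1$ and
\[
\cH=\{0,2,\dots,2n-2\}\cup\{\ell-2n,\dots,\ell-4,\ell-2\}.
\]
The region $\Sigma$ is tiled by the \emph{layers} $\Pi+ij$, $j\in\cH$, and the \emph{central region} $\Sigma_0$ between $\gamma+2in$ and $\gamma+i(\ell-2n)$. The latter has height $\ell-4n\in[4,8)$. We have
\begin{equation}\label{eq:formula}
Q_*(\zeta)=\sum_{j\in\cH}q(\zeta+ij)+\int_{2n}^{\ell-2n}G(\zeta+is)\,ds,\qquad\zeta\in\Pi.
\end{equation}
To see this, replace $\zeta$ by $\zeta+2i$. The sum changes by $q(\zeta+2in)-q(\zeta+i(\ell-2n))$, and the integral changes by the opposite amount. So the right side is $2i$-periodic. It also has the correct principal parts, and it tends to $0$ at both ends.

\subsection{The cost of the central region}\label{sec:cost}
Let $\cM=\cH\cap[\ell/4,3\ell/4]$ index the \emph{middle layers}. We introduce two nonnegative functions:
\begin{align*}
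\cD(\zeta)&=\sum_{j\in\cM}V(\zeta+ij)-\Bigl|\sum_{j\in\cM}q(\zeta+ij)\Bigr|,&&\zeta\in\Pi,\\
\mathcal E(\zeta)&=\int_0^2|G(\zeta+is)|\,ds-|q(\zeta)|,&&\zeta\in\Sigma_0.
\end{align*}
The first is the saving in the middle layers, and the second is the cost of the central region.

\begin{lemma}\label{lem:cost}
$\int_{\Sigma_0}\mathcal E\lesssim\ell^{-1}\int_\Pi\cD$.
\end{lemma}
\begin{proof}
Partition the $t$-axis into consecutive intervals $I_\nu$, $\nu\in\ZZ$, of length $\ell/100$. Let $\omega^\nu$ be the value of $\omega$ at the center of $I_\nu$. Let $\cD_\nu$ be the integral of $\cD$ over the part of $\Pi$ where $\dist(t,I_\nu)\le\ell$. Consider the boxes
\[
B_\nu=\{t\in I_{\nu-1}\cup I_\nu\cup I_{\nu+1},\ |y-\ell/2|\le\ell/10\}.
\]
We refer to the set $|y-\ell/2|\le20$ as the \emph{band}.

We call $\nu$ \emph{good} if $|q|\ge V/2$ on $B_\nu+i[0,2]$, and \emph{bad} otherwise. On good boxes we set
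\[
g=q'/q,\qquad Z=\cS g.
\]
Both functions are $O(1/\ell)$, and $\Re Z(\zeta)=\arg\bigl(q(\zeta+2i)/q(\zeta)\bigr)$. Put
\[
\Phi_\nu=\ell^{-2}\int_{B_\nu}(\Re Z)^2\quad\text{for good }\nu,\qquad\Phi_\nu=1\quad\text{for bad }\nu.
\]
Since $\Re Z$ is harmonic, for good $\nu$ we have
\begin{equation}\label{eq:mean}
|\Re Z|+|Z'|\lesssim\Phi_\nu^{1/2}\quad\text{on the part of the band over }I_\nu.
\end{equation}

\textit{Step 1:} $\sum_\nu\omega^\nu\Phi_\nu\lesssim\ell^{-2}\int_\Pi\cD$.

Let $\nu$ be bad. By \eqref{eq:slow}, we have $V-|q|\ge V/4$ on a disk of radius $\asymp\ell$ near $B_\nu$. Most of this disk is covered by middle layers. Hence $\omega^\nu\Phi_\nu\lesssim\ell^{-2}\cD_\nu$.

Let $\nu$ be good. For any finite sequence of nonzero complex numbers,
\[
\sum|z_j|-\Bigl|\sum z_j\Bigr|\gtrsim\sum\min(|z_j|,|z_{j+1}|)\,\arg^2(z_{j+1}/z_j),
\]
as one sees by pairing consecutive terms in the two possible ways. Therefore the part of $B_\nu$ outside the band contributes $O(\cD_\nu)$ to $\omega^\nu\int_{B_\nu}(\Re Z)^2$. On the band we use \eqref{eq:mean} over good intervals and $|Z|\lesssim1$ over bad ones. We obtain
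\[
\omega^\nu\Phi_\nu\lesssim\ell^{-2}\cD_\nu+\ell^{-1}\sum_{|\mu-\nu|\le1}\omega^\mu\Phi_\mu.
\]
The series $\sum\omega^\nu\Phi_\nu$ converges, because $V$ is integrable. Summing over $\nu$ and absorbing the last term into the left side, we complete Step~1.

\textit{Step 2:} If $\zeta\in\Sigma_0$ and $t=\Re\zeta$, then $\mathcal E(\zeta)\lesssim\omega(t)\psi^2$, where
\[
\psi=\sup_\nu e^{-\dist(t,I_\nu)}\Phi_\nu^{1/2}.
\]

Let $T\in[0,\infty]$ be the distance from $t$ to the union of the bad intervals. Then $e^{-T}\le\psi$. Since $\mathcal E\lesssim\omega$, we may assume that $\psi$ is small, and hence that $T$ is large. Let $g_0=\frac i2\Im Z(\zeta)$. For a point $\zeta'$ of the band, write $r=|\Re\zeta'-t|$.

For $r<T$, integration of \eqref{eq:mean} gives $|Z(\zeta')-2g_0|\lesssim e^{2r}\psi$. Now $Z-2g_0=\cS(g-g_0)$. So the truncated version of \eqref{eq:invert} gives
\[
|g(\zeta')-g_0|\lesssim e^{2r}\psi+e^{-(T-r)}\lesssim e^{2r}\psi
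\]
for $r\le T-1$ and $|y-\ell/2|\le15$. It follows that, at these heights,
\[
|q'(\zeta')-g_0q(\zeta')|\lesssim\omega(t)\,e^{5r/2}\psi.
\]
This bound holds for $r>T-1$ as well, by \eqref{eq:slow}, because then $e^r\psi\gtrsim1$.

We apply $\cK$ and use $5/2<\pi$. This gives $|G'-g_0G|\lesssim\omega(t)\psi$ on the segment $[\zeta,\zeta+2i]$. On this segment $|G|\asymp\omega(t)$, by \eqref{eq:G}. Since $g_0$ is purely imaginary,
\[
\partial_s\arg G=\Re(G'/G)=O(\psi).
\]
Thus $\mathcal E(\zeta)=\int_0^2|G|-|\int_0^2G|\lesssim\omega(t)\psi^2$, which completes Step~2.

Integrating in $t$, we get $\int_{\Sigma_0}\mathcal E\lesssim\ell\sum_\nu\omega^\nu\Phi_\nu$. The lemma now follows from Step~1.
\end{proof}

On $\Pi$ we define
\[
M(\zeta)=\sum_{j\in\cM}q(\zeta+ij)+\int_{2n}^{\ell-2n}G(\zeta+is)\,ds,\qquad A=\max\bigl(|M|,\sqrt\ell\,\omega(t)\bigr).
\]
By \eqref{eq:slow} and \eqref{eq:G} we have $|M'|\lesssim\omega$, and so
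\begin{equation}\label{eq:A}
|\nabla\log A|+|\nabla(\bar M/A)|\lesssim\ell^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:mass}
For large $\ell$,
\[
\int_\Pi A\le\int_{\Sigma_0}V+\sum_{j\in\cM}\int_{\Pi+ij}V-\frac12\int_\Pi\cD.
\]
\end{lemma}
\begin{proof}
The indicator functions of $\Pi$ and of $\Sigma_0$ are both differences of two vertical translates of the indicator function of the region above $\gamma$. Hence, by Fubini's theorem,
\[
\int_\Pi\int_{2n}^{\ell-2n}|G(\zeta+is)|\,ds=\int_{\Sigma_0}\int_0^2|G(\zeta+is)|\,ds\le\int_{\Sigma_0}(V+\mathcal E).
\]
By Lemma~\ref{lem:cost}, the required inequality holds with $|M|$ in place of $A$ and $3/4$ in place of $1/2$.

At a point where $A>|M|$, we have $|\sum_{j\in\cM}q(\zeta+ij)|\lesssim\sqrt\ell\,\omega$. So $\cD\gtrsim\ell\omega$ there, and $A-|M|\le\cD/4$.
\end{proof}

\subsection{The new weight}\label{sec:newweight}
From now on, implicit constants may depend on $\ell$ unless stated otherwise. Put
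\[
\lambda=\langle Q_*,w\chi\rangle,\qquad R=-\eta\lambda Q_0,\qquad
A'=A+\Re(R\bar M/A)+3|R|^{3/2}A^{-1/2}.
\]

We have $|M+R|\le A'$. Indeed, if $|R|\le A$, then
\[
|M+R|\le\bigl(A^2+2\Re R\bar M+|R|^2\bigr)^{1/2}\le A+\Re(R\bar M/A)+|R|^2/(2A).
\]
If $|R|>A$, then $|M+R|\le2|R|\le A'$.

Next, $A'$ is a weight. On $\Pi\setminus\gamma'$ we have $\rho\ge1/2$ and $|R'|\le6\rho|R|$, by \eqref{eq:koebe}. With $x=|R|/A$, the estimate \eqref{eq:A} gives
\[
|\nabla A'|\le10\rho A(1+x+3x^{3/2})\le20\rho A(1-x+3x^{3/2})\le20\rho A'.
\]
Hence $|\nabla\log(A'/\rho^2)|\le24\rho$.

We now define
\[
W'(\zeta)=A'(\zeta)+\sum_{j\in\cH\setminus\cM}V(\zeta+ij).
\]
By \eqref{eq:formula}, $|Q^\flat|\le W'$.

Each term of the sum is a restriction of the weight $V$ to the two halves of a layer. As $\eps\to0$, all the regions involved converge to straight strips. So the corresponding functions $\varphi$ from \eqref{eq:restrict} are bounded away from $1$ at the points $w=\pm i$. By the remark after \eqref{eq:pick}, $1-\varphi\gtrsim e^{-2d}$. Thus \eqref{eq:restrict} gives the gradient estimate in (ii).

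The same construction with $\eta=0$ produces a weight which dominates $|Q_*|$ and is $O(\omega_0)$ at $w=\pm i$. Together with \eqref{eq:pompeiu} this proves (iii). In particular $|\lambda|\lesssim\omega_0$, which gives the rest of (ii). Property (iv) follows from the Harnack inequality for $W$.

Finally, in the coordinate $\zeta$ the differential $Q_0$ has simple poles and decays like $e^{-\pi|t|}$. So Lemma~\ref{lem:mass} gives
\begin{equation}\label{eq:total}
\int W'\le\int W-\frac12\int_\Pi\cD-\eta\,\Xi+O(\eta^{3/2}\omega_0),
\qquad\Xi=\Re\Bigl(\lambda\int_\Pi\frac{Q_0\bar M}A\Bigr).
\end{equation}
Note that $\Xi$ does not depend on $\eta$, and $|\Xi|\lesssim\omega_0$.

\subsection{A definite loss}
\begin{lemma}\label{lem:loss}
For large $\ell$ there is $\theta_1=\theta_1(\ell)>0$ such that, if $\eps\le\theta_1$ and $\int_\Pi\cD\le\theta_1\omega_0$, then $\Xi\ge\theta_1\omega_0$.
\end{lemma}
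\begin{proof}
Otherwise there is a sequence of data with $\omega_0=1$, $\eps\to0$, $\int\cD\to0$ and $\limsup\Xi\le0$. Passing to a subsequence, we may assume that $V$ and $q$ converge locally uniformly in the strip $0<s<\ell$, and that $\chi$ converges in $C^{k-1}$. We keep the same notation for the limits.

In the limit $\cD=0$. So $|q|=V>0$ on the middle layers, and $q(\zeta+2i)/q(\zeta)$ is positive on an open set. This ratio is therefore a constant $e^{-2\kappa}$. By \eqref{eq:slow}, $\kappa=O(1/\ell)$; here and in the rest of this proof the implicit constants are absolute.

The function $e^{-i\kappa\zeta}q(\zeta)$ extends to a $2i$-periodic entire function which grows at most like $e^{O(|t|/\ell)}$. Hence it is constant. By \eqref{eq:formula}, in the coordinate $w$ we have
\[
Q_*=b\,w^{-2}e^{i\kappa\zeta},\qquad0<\Im\zeta<2,
\]
with $b\ne0$. Moreover, $M$ is a positive multiple of $Q_*$, and $A=|M|$.

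The integrands in \eqref{eq:pompeiu} are uniformly bounded, so we may pass to the limit in $\lambda$:
\[
\lambda\to-\frac b\pi\int\frac{e^{i\kappa\zeta}\,\db\chi}{w}=b\,\bigl(\chi(0)+O(1/\ell)\bigr)=b\,\bigl(1+O(1/\ell)\bigr).
\]
The mean value of $w^2Q_0$ over the circle $|w|=r$ is $1$ for $1/4<r<1$, and $0$ for $r<1/4$ and $r>1$. Hence
\[
\int\frac{Q_0\bar M}A\to\frac{\bar b}{|b|}\int Q_0\,\frac w{\bar w}\,e^{-i\kappa t}=\frac{\bar b}{|b|}\bigl(2\pi\log4+O(1/\ell)\bigr).
\]
So $\Xi$ has a positive limit when $\ell$ is large, a contradiction.
\end{proof}

We now fix $\eta$ small in terms of $\theta_1$ and $\ell$. If $\int\cD\ge\theta_1\omega_0$, then the term containing $\cD$ dominates the last two terms in \eqref{eq:total}. Otherwise Lemma~\ref{lem:loss} applies. In both cases we obtain (i), and Proposition~\ref{prop:push} is proved.\qed

\section{The pullback operator}\label{sec:pull}

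In the rest of the paper $\ell\ge\ell_0$ is fixed, together with the constants of Proposition~\ref{prop:push}.

\subsection{Changing the curve}
For non-real $\tau$ the critical value leaves the curve, and we have to bend the curve to follow it. The next lemma estimates the effect on the norm.

Let $\Gamma=h(\RR)$ be as before. Let $\Psi$ be a $C^k$-diffeomorphism of $\CC$ which fixes $0$ and $1$ and is complex affine on $|w|\ge2$. Assume that $\db\Psi$ vanishes on $\Gamma$ with its derivatives of order less than $k$, and that $\|D\Psi-\mathrm{Id}\|_{C^{k-1}}\le\vartheta$. For a vector field $v$ on $\Gamma$, put $\Psi_*v=(v\,\partial\Psi)\circ\Psi^{-1}$.

\begin{lemma}\label{lem:bend}
Let $Q\in\cQ(\Psi(\Gamma))$, and let $W'\ge|Q|$ be a weight for $\Psi(\Gamma)$ satisfying (ii) of Proposition~\ref{prop:push}. If $\vartheta$ is small enough and $v(0)=v(1)=0$, then
\[
|\langle Q,\Psi_*v\rangle|\le N(v)\Bigl(\int W'+O(\vartheta\omega_0)\Bigr).
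\]
\end{lemma}
\begin{proof}
We first show that $W''=(W'\circ\Psi)|\partial\Psi|^2$ is a weight for $\Gamma$.

Let $\Omega$ be a component of $\CC\setminus\Gamma$. Uniformize $\Omega$ and $\Psi(\Omega)$ by $\DD$, with base points $\pm i$ and $\Psi(\pm i)$. Then $\Psi$ becomes a quasiconformal self-map $\hat\Psi$ of $\DD$, which we may assume to fix $0$ and $1$.

The Beltrami coefficient of $\Psi$ is supported in $|w|\le2$, and its derivatives of order $j\le5$ are $O(\vartheta\dist(w,\Gamma)^{k-1-j})$. Recall that $k$ is large. By \eqref{eq:holder} and Koebe's theorem, the Beltrami coefficient of $\hat\Psi$ has $C^5$-norm $O(\vartheta)$ and vanishes to order five on $\partial\DD$. Reflecting it in the circle and applying the Schauder estimates for the Beltrami equation, we get $\|\hat\Psi-\mathrm{id}\|_{C^5(\overline\DD)}\lesssim\vartheta$.

Consider
\[
J(u)=|\partial\hat\Psi(u)|\,\frac{1-|u|^2}{1-|\hat\Psi(u)|^2}.
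\]
Then $\|J-1\|_{C^3(\overline\DD)}\lesssim\vartheta$. At each point of the circle, $\hat\Psi$ agrees to order four with a conformal germ preserving the circle, and so $J-1$ vanishes there together with its gradient. Since $1-|u|\asymp e^{-d}$, on $\Omega$ we obtain
\[
|\log J|+|\nabla\log J|/\rho+|\db\Psi|\lesssim\vartheta e^{-2d}.
\]
If $\tilde\rho$ is the hyperbolic density of $\Psi(\Omega)$, then $W''/\rho^2=J^2\cdot(W'/\tilde\rho^2)\circ\Psi$. The margin $\theta e^{-2d}$ in (ii) absorbs the above errors, so $W''$ is a weight. By \eqref{eq:growth}, $\int W''=\int W'+O(\vartheta\omega_0)$.

Now let $F=(Q\circ\Psi)(\partial\Psi)^2$, and let $S$ be the pointwise $\db$-derivative of $F$ away from its poles. By \eqref{eq:growth} and the Cauchy estimate for $Q'$, the function $S$ is $O(\vartheta\omega_0)$. It is supported in $|w|\le2$. Put
\[
E(w)=\frac1\pi\int\frac{u(u-1)\,S(u)}{w(w-1)(w-u)}\,dA(u).
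\]
Then $F-E\in\cQ(\Gamma)$. At each point other than $0$ and $1$, its residue is $\partial\Psi$ times the corresponding residue of $Q$. Therefore $\langle Q,\Psi_*v\rangle=\langle F-E,v\rangle$.

Finally, $|F|\le W''$, and $|E|$ is bounded by $O(\vartheta\omega_0)$ times the function $1/(|w||w-1|(1+|w|))$. This function is a weight by \eqref{eq:koebe}, and the lemma follows.
\end{proof}

\subsection{Definition of the operator}
Let $f$, $P$, $\xi_0$, $\xi_1$, $\tau_0$ be as in Theorem~\ref{main3}. Let $H$ be a normalized $\eps$-straight embedding, and let $\tau\in\CC$, where $\eps$ and $|\tau|$ are small.

We first rescale $H$ near $\xi_0$:
\[
h(x)=\frac{H(\xi_0+x(\xi_1-\xi_0))-H(\xi_0)}{H(\xi_1)-H(\xi_0)}.
\]
Next we bend the curve $\Gamma=h(\RR)$ by the map
\begin{equation}\label{eq:Psi}
\Psi(w)=\frac{w-\tau+\chi_h(w)(\tau+\alpha w)}{1-\tau},\qquad\alpha=-\eta\log\bigl(4h(1/4)\bigr).
\end{equation}
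It satisfies the assumptions of Lemma~\ref{lem:bend} with $\vartheta\asymp\eps+|\tau|$. The embedding $\tilde h=\Psi\circ h$ is normalized and $O(\vartheta)$-straight.

Let $\Psi_0$ be the diffeomorphism of $\RR$ given by \eqref{eq:Psi} for $h=\mathrm{id}$ and $\tau=\tau_0$. Put
\[
\tilde f(x)=\Psi_0^{-1}\left(\frac{f(x)-f(0)}{\xi_1-f(0)}\right)\ge0,
\qquad
(\cT_\tau H)(x)=\sgn(x)\,\frac{\tilde h(\tilde f(x))^{1/\ell}}{\tilde h(\tilde f(1))^{1/\ell}}.
\]
Then $\cT_\tau H$ is a normalized embedding, and its image is a scalar multiple of $\Psi(\Gamma)^*$. Clearly $\cT_{\tau_0}\mathrm{id}=\mathrm{id}$. By \eqref{eq:chi}, each value of $\cT_\tau H$ is a holomorphic function of $\tau$ and of finitely many values of $H$. It is real when these are real.

For $x\in P\setminus\{0\}$ we have $\tilde f(x)=(f(x)-\xi_0)/(\xi_1-\xi_0)\ge1$, so the cutoff plays no role. Since $f(1)=0$, for such $x$ we get
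\begin{equation}\label{eq:thurston}
(\cT_\tau H)(x)=\sgn(x)\left(1+\frac{H(f(x))}{a}\right)^{1/\ell},
\end{equation}
where
\begin{equation}\label{eq:a}
-a=H(\xi_0)+\tau\bigl(H(\xi_1)-H(\xi_0)\bigr).
\end{equation}
Thus on $P$ our operator is Thurston's pullback, with the critical value displaced by $\tau$.

\subsection{The derivative of the operator}
A variation of $H$ is a vector field $v$ on $H(\RR)$. Let $\hat v$ be the variation of $\cT_\tau H$ produced by $v$ and by a variation $\dot\tau$ of $\tau$. Affine changes of coordinates do not affect $N$, and we make them freely.

\begin{lemma}\label{lem:deriv}
If $\eps+|\tau|$ is small enough, then for every $Q\in\cQ(\Psi(\Gamma)^*)$ and every weight $W\ge|Q|$,
\[
|\langle Q,\hat v\rangle|\le N(v)\Bigl(\int W-\frac\theta2\,\omega_0\Bigr)+O(|\dot\tau|\,\omega_0),
\]
where $\omega_0$ is given by Proposition~\ref{prop:push}. Consequently there is $K=K(\ell)$ such that $N(v)\le K$ and $|\dot\tau|\le1$ imply $N(\hat v)\le K$.
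\end{lemma}
\begin{proof}
We regard $v$ as the variation of $h$, so that $v(0)=v(1)=0$. By \eqref{eq:three}, its values at $h(\pm1/4)$ and $h(\pm1/2)$ are $O(N(v))$. Let $\tilde v$ be the variation of $\tilde h$. Differentiating \eqref{eq:Psi}, we find that modulo affine fields on $\Psi(\Gamma)$,
\[
\tilde v=\Psi_*v+\frac{\dot\alpha\,w\chi_h+(\tau+\alpha w)\dot\chi+\dot\tau\chi_h}{1-\tau}\circ\Psi^{-1}.
\]
Here $\dot\chi$ comes from the variation of the coefficients of the polynomials in \eqref{eq:chi}. By Whitney's theorem it extends to a flat function of norm $O(N(v))$.

We apply Proposition~\ref{prop:push} to $\tilde h$ and the cutoff $\chi=\chi_h\circ\Psi^{-1}$. With $Q_0$ the differential associated to $\tilde h$,
\[
\dot\alpha=-\eta\,\frac{v(h(1/4))}{h(1/4)}=-\eta\langle Q_0,\Psi_*v\rangle+O(\vartheta N(v)).
\]
Therefore, modulo affine fields,
\[
\tilde v=\Psi_*v-\eta\langle Q_0,\Psi_*v\rangle\,w\chi+F,
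\]
where $F$ is flat for $\Psi(\Gamma)$ and $\|F\|_{C^k}\lesssim\vartheta N(v)+|\dot\tau|$. The field $\hat v$ differs from $\tilde v^*$ by a linear field. Hence
\[
\langle Q,\hat v\rangle=\langle Q_*,\tilde v\rangle=\langle Q^\flat,\Psi_*v\rangle+\langle Q_*,F\rangle.
\]
We estimate the first term by Lemma~\ref{lem:bend} and parts (i), (ii) of Proposition~\ref{prop:push}, and the second term by part (iii).
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
We may assume that $\eps$ is small in terms of $\ell$.

\textit{Step 1: uniform bounds.} We claim that if $\delta$ is small, then for $|\tau|<\delta$ all the iterates $H^n_\tau=\cT_\tau^n(\mathrm{id})$ are defined and $\eps$-straight, and that their $\tau$-derivatives satisfy $N\le K$.

Suppose this holds for $n$. Then $H^{n+1}_\tau$ is defined and holomorphic in $\tau$. By Lemma~\ref{lem:deriv}, its derivative satisfies $N\le K$. Fix $x,y,z$, and put
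\[
D(\tau)=\Delta(x,y)-\Delta(x,z),\qquad\Lambda=1+\bigl|\log(|x-y|/|x-z|)\bigr|,
\]
where $\Delta$ refers to $H_\tau^{n+1}$. Then $D(\tau_0)=0$, and $|D'|\lesssim K(\Lambda+|D|)$ by \eqref{eq:three}. Gronwall's inequality gives $|D|\lesssim K\delta\Lambda$. So $|D|\le\eps\Lambda$ for a choice of $\delta$ which depends only on $\ell$ and $\eps$.

\textit{Step 2: convergence on $P$.} By \eqref{eq:thurston}, $\cT_\tau$ induces a holomorphic map on the finite-dimensional space of normalized configurations $H|_P$ near $\mathrm{id}$. Let $\mathcal L$ be its derivative with respect to $H$ at the fixed point $(\mathrm{id},\tau_0)$.

Let $N_P$ be the norm defined like $N$, but using only differentials with poles in $P$. By the Hahn--Banach theorem, a vector field $v$ on $P$ extends to $\RR$ with $N(v)=N_P(v)$. Apply Lemma~\ref{lem:deriv} with $\dot\tau=0$ to a nonzero $Q$ with poles in $P$. By (iv) of Proposition~\ref{prop:push}, $\omega_0$ has a positive lower bound which does not depend on $W$. Hence $|\langle Q,\mathcal Lv\rangle|<N_P(v)\|Q\|$ for $v\ne0$. The dimension is finite, so $\mathcal L$ is a strict contraction.

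It follows that $H^n_\tau|_P$ converges for $\tau$ near $\tau_0$. By Step~1 and Vitali's theorem, it converges on the whole disk $|\tau|<\delta$. Let $H_\tau$ be the limit, and define $a(\tau)$ by \eqref{eq:a}. Then (i), (ii) and (iii) hold.

\textit{Step 3: univalence.} For $x\in P\setminus\{0\}$ write $H_\tau(x)=\sgn(x)e^{L_\tau(x)}$, where $L_\tau(x)$ is the continuation of $\log|x|$. Then
\[
e^{\ell L_\tau(x)}=1+H_\tau(f(x))/a(\tau).
\]
Suppose that $a(\tau_1)=a(\tau_2)$, and put $D=L_{\tau_1}-L_{\tau_2}$. We make two observations:
\begin{enumerate}[(a)]
\item if $f(x)=0$ or $D(f(x))=0$, then $D(x)\in(2\pi i/\ell)\ZZ$;
\item if $D(x')=0$ and $1/4\le|x/x'|\le4$, then $|D(x)|\le2\eps(1+\log4)<2\pi/\ell$, by (iii).
\end{enumerate}

We have $D(x_0)=0$. Suppose that $D$ vanishes at the points $x_0,\dots,x_j$ of the net. Since $P\subset[-2,2]$, observation (b) applies to all $x\in P$ with $|x|\ge2^{-j-1}$. By (a) and backward induction along orbits, $D=0$ on $P\cap S_{2^{-j-1}}$. In particular $D(x_{j+1})=0$ if $j<m$.

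We conclude that $H_{\tau_1}=H_{\tau_2}$ on $P$. By (ii), $\tau_1=\tau_2$.\qed

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{sec:proofs}

In this section $f=f_{a_0}$ is non-regular, so $a_0>1$. We write $\beta=\beta_{a_0}$ and $c_n=f^n(0)$.

If $|c_n|<r$, the \emph{pullback chain} of $(-r,r)$ at time $n$ consists of the intervals $U_n=(-r,r)$ and $U_j\ni c_j$, $0\le j<n$, where $U_j$ is a component of $f^{-1}(U_{j+1})$. We will repeatedly use the following remark:
\begin{equation}\label{eq:hit}
\text{if }j<n\text{ and }0\in U_j,\quad\text{then}\quad\sup_{x\in U_j}|x|^\ell\le|U_{j+1}|\le\beta(r)r^\ell.
\end{equation}

\subsection{Large derivatives}
The following lemma is a form of the known relation between backward contraction and large derivatives; cf.~\cite{LS}.

\begin{lemma}\label{lem:LD}
If $\beta(r)\to0$ as $r\to0$, then $|Df^n(c_1)|\to\infty$.
\end{lemma}
\begin{proof}
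Fix a small $r_0>0$, and first consider times $n$ with $|c_n|<r_0$. Take the pullback chain of $(-r,r)$ at time $n$, with $r=2|c_n|$. Let $j<n$ be the largest index with $0\in U_j$. By the Koebe Principle and \eqref{eq:hit},
\begin{equation}\label{eq:factor}
|Df^{n-j}(c_{j+1})|\gtrsim r^\ell/|U_{j+1}|\ge1/\beta(r).
\end{equation}
If $r_0$ is small, this factor is at least $2$, and $|c_j|<|c_n|$. If $j>0$, we repeat the argument at time $j$. In this way $|Df^n(c_1)|$ is written as a product of factors \eqref{eq:factor}.

Suppose the product is at most $K'$. Then the number of factors is bounded in terms of $K'$. In each of them $r$ is bounded below, and hence so is $|U_{j+1}|$. Since $f^{n-j-1}$ is monotone on $U_{j+1}$, the time $n-j$ is bounded. Thus $n$ is bounded, and the derivative tends to infinity along the times under consideration.

For a general $n$, we split the orbit at its last visit to $(-r_0,r_0)$ and use uniform expansion outside this interval.
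\end{proof}

\subsection{Regular windows}
\begin{proposition}\label{prop:porous}
Suppose that $\liminf_{r\to0}\beta(r)=0<\limsup_{r\to0}\beta(r)$. Then there is a sequence of intervals $J_n$ of regular parameters such that $|J_n|\to0$ and $\dist(a_0,J_n)=O(|J_n|)$.
\end{proposition}
\begin{proof}
Fix a small $\eps$, and let $\delta$ be given by Theorem~\ref{main3}.

The function $r^\ell\beta(r)$ is non-decreasing. So the hypothesis also holds along the sequence $r=400^{-j}$. Consequently, for every small enough $b>0$ there are arbitrarily small $r$ with
\[
\beta(400r)\le b<\beta(r).
\]
We fix such a $b$, with $400^\ell b$ much smaller than $\delta$, and consider one of these values of $r$. Implicit constants below may depend on $\ell$ and $b$, but not on $r$.

\textit{Step 1: a branch of definite size.} Let $n$ be the least time at which the pullback chain of $(-r,r)$ has $|U_1|>br^\ell$. Let $\tilde U_j$ be the pullback chain of $(-400r,400r)$ at time $n$.

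If $0\in\tilde U_j$ for some $1\le j<n$, then $\tilde U_j\subset(-r,r)$ by \eqref{eq:hit}. This contradicts the minimality of $n$. So $f^{n-1}$ is a diffeomorphism on $\tilde U_1$.

The interval $(-40r,40r)$ has hyperbolic length less than $\log2$ in $(-400r,400r)$. By expansion of cross-ratios, for $1\le j<n$ the moduli of any two points of $U_j$ differ by a factor less than $2$.

Let $q\le n$ be the first positive time with $|c_q|<20r$. Then $U_q\subset(-40r,40r)$. By \eqref{eq:hit} and the choice of $q$, the pullback chain of $(-400r,400r)$ at time $q$ does not meet $0$ at the times $1,\dots,q-1$. Let $\psi$ be the corresponding inverse branch of $f^{q-1}$. It has the following properties:
\begin{itemize}
\item its image contains $c_1$ and has length at most $b(400r)^\ell$;
\item on $(-40r,40r)$ it has bounded distortion, and $|\psi'|\gtrsim r^{\ell-1}$, because the image of this interval contains $U_1$;
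\item $|f^j(\psi(z))|\ge|c_{j+1}|/2\ge10r$ for $|z|<40r$ and $0\le j\le q-2$.
\end{itemize}

\textit{Step 2: the net.} Choose $m$ with $r\le2^{-m}<2r$, and choose $x_0=1,x_1,\dots,x_m$ by Lemma~\ref{lem:net}. Note that $2x_m<x_{m-2}<16r$. Let $P$ consist of the points
\[
\pm x_j,\qquad\xi_0=\psi(0),\qquad\psi(\pm x_m),\qquad\psi(\pm x_{m-2}),
\]
and their forward orbits up to the first visit to $0$. By Step~1, $P$ is a net of depth $m$.

We have $r^\ell\le\xi_1-c_1\lesssim r^\ell$ and $|\xi_0-c_1|\le b(400r)^\ell$. Hence $|\tau_0|<\delta/2$, and Theorem~\ref{main3} applies.

\textit{Step 3: an attracting cycle.} Let $\tau$ be real, and put $g=f_{a(\tau)}$ and $\varrho=H_\tau(x_m)$. The map $H_\tau$ is real and injective and depends continuously on $\tau$, so it preserves order. By (i) of Theorem~\ref{main3}, $H_\tau(-x_j)=-H_\tau(x_j)$.

It follows that $g^{q-1}$ maps the interval with endpoints $H_\tau(\psi(\pm x_{m-2}))$ diffeomorphically onto the interval with endpoints $\pm H_\tau(x_{m-2})$, and it sends $H_\tau(\xi_0)$ to $0$. Parts (i)--(iii) of Theorem~\ref{main3} give $a(\tau)\asymp1$, $H_\tau(x_{m-2})\ge\frac32\varrho$, and
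\[
|H_\tau(\psi(\pm x_m))-H_\tau(\xi_0)|\asymp H_\tau(\xi_1)-H_\tau(\xi_0)\asymp\varrho^\ell.
\]
By the Koebe Principle, $|Dg^{q-1}|\asymp\varrho^{1-\ell}$ between the points $H_\tau(\psi(\pm x_m))$.

Let $\kappa>0$ be a small constant, and suppose that $|\tau|\le\kappa^\ell$ and $|x|\le\kappa\varrho$. Then $|g(x)-H_\tau(\xi_0)|\lesssim\kappa^\ell\varrho^\ell$, and so
\[
|g^q(x)|\lesssim\kappa^\ell\varrho,\qquad|Dg^q(x)|\lesssim\kappa^{\ell-1}.
\]
The intermediate iterates of $x$ have modulus $\gtrsim\varrho$. Hence, for a choice of $\kappa$ independent of $r$, the map $g$ has an attracting cycle of period exactly $q$.

\textit{Step 4: passing to the parameter.} Let $J=a([-\kappa^\ell,\kappa^\ell])$. The function $a(\tau)$ is univalent on $|\tau|<\delta$, and $|\tau_0|<\delta/2$. By the Koebe Distortion Theorem,
\[
\dist(a_0,J)\le|a(\tau_0)-a(0)|\lesssim|J|.
\]
As $r\to0$ we have $q\to\infty$. Intervals $J$ with different periods $q$ are disjoint, and they all lie in $(0,2^{1/\ell}]$. So their lengths tend to $0$.
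\end{proof}

\subsection{Proof of Theorem \ref{main2}}
By the Lebesgue Density Theorem, almost every non-regular parameter is a density point of the set of non-regular parameters. By Proposition~\ref{prop:porous}, at such a parameter either $\beta(r)\to0$ or $\liminf\beta(r)>0$. In the first case (ii) holds, by Lemma~\ref{lem:LD} and Theorem~\ref{thm:bss}(a). The second case is (iii).\qed

\subsection{Proof of Theorem \ref{main1}}
Regular, stochastic and infinitely renormalizable maps have physical measures. By Theorem~\ref{main2}, it remains to consider a map $f$ which has bounded geometry and is at most finitely renormalizable. Its critical point is recurrent, since $\beta(r)>0$ for all small $r$.

Let $I$ be a small nice interval, and write $I'=(-r,r)$. Let $U\ni c_1$ be the component of the domain of the first entry map to $I'$. Since $I'$ is nice, $U$ contains every pullback of $I'$ which contains $c_1$. Thus $|U|=\beta(r)r^\ell$.

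By a lemma of Martens \cite{M}, the entry map $U\to I'$ extends to a diffeomorphism of an interval $\tilde U\supset U$ onto $I$. The interval $\tilde U$ lies in the component of the domain of the first entry map to $I$ which contains $c_1$. The right endpoint of this component is $f(r)$. So the right component of $\tilde U\setminus U$ has length at most $f(r)-c_1\le2r^\ell$.

Suppose that $|I'|/|I|\le1/10$. Expansion of cross-ratios then gives
\[
\beta(r)=|U|/r^\ell\lesssim|I'|/|I|.
\]
Since $f$ has bounded geometry, the ratio $|I'|/|I|$ is therefore bounded below for all small nice intervals $I$.

In particular, this holds along the principal nest of the last renormalization of $f$. By Theorem~\ref{thm:bss}(b), this renormalization has a physical measure, and hence so does $f$. As noted in \S\ref{sec:real}, its basin has full measure.\qed

\end{document}
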